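# Tits' centre conjecture for convex subsets: finite orbits, instability over arbitrary fields, and a counterexample to the radius bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a convex subset of a spherical building that is not completely reducible. The strong form of Tits' centre conjecture asserts that the stabiliser of $C$ fixes a point of $C$. We prove this up to bounded finite index, in every type and dimension. We prove it outright for groups with no non-solvable finite quotient, and for groups with connected Zariski closure. We also prove it in full for the destabilising loci of invariant theory, over every field. This gives a Kempf–Rousseau theorem for rational orbits and settles Galois ascent for cocharacter-closed orbits of connected reductive groups. Finally, we answer a question of Kleiner and Leeb in the negative: $C$ can have circumradius greater than $\pi/2$.

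## 1. Introduction

Let $\Delta$ be a spherical building with its CAT(1) metric. Points at distance $\pi$ are *opposite*. A subset $C$ is *convex* if it contains the geodesic between any two of its non-opposite points. Write $C^u$ for the set of points of $C$ with no opposite in $C$. Following Serre [S], $C$ is *completely reducible* if $C^u=\emptyset$.

A subgroup of a reductive group $G$ is $G$-completely reducible exactly when its fixed set in the building has this property. McNinch and Testerman [McT] use this criterion to study $\mathrm{SL}_2$-homomorphisms over arbitrary fields without case analysis. The main structural conjecture behind such uniformity and rationality questions is the following; see [Mu, Ch. 2, §3], [R] and [BMR1, §2].

**Strong centre conjecture.** *If a closed convex set $C\subset\Delta$ is not completely reducible, then every group of automorphisms of $\Delta$ that stabilises $C$ fixes a point of $C$.*

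### Previous results

* For convex *subcomplexes* of thick buildings, the conjecture was proved case by case by Mühlherr–Tits [MT], Leeb–Ramos-Cuevas [LR] and Ramos-Cuevas [RC1].
* For general convex subsets, Balser and Lytchak [BL] proved it when $\dim C\le2$, and when $C$ has intrinsic radius at most $\pi/2$. Further special cases are in [BMR1].
* The destabilising loci of invariant theory are usually not subcomplexes. Kempf [K] and Rousseau [R] constructed optimal cocharacters for them, and these descend to perfect fields. The corresponding problem over imperfect fields is a principal motivation for the strong conjecture [BMR2, §7].
* Kleiner and Leeb [KL, Question 1.5] asked whether a convex subset that is not a building must have circumradius at most $\pi/2$. Ramos-Cuevas [RC2] proved this for subcomplexes in type $A_n$, for top-dimensional subcomplexes in type $D_n$, and for many fixed point sets.

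### New results

**Theorem A.** *For each finite Coxeter system $W$ there is an integer $N$ with the following property. Let $\Delta$ be a building of type $W$, let $C\subset\Delta$ be convex and not completely reducible, and let $\Gamma\le\operatorname{Aut}\Delta$ stabilise $C$.*

1. *$\Gamma$ has an orbit of at most $N$ points in $C^u$.*
2. *If every quotient of $\Gamma$ of order at most $N!$ is solvable, then $\Gamma$ fixes a point of $C^u$.*
3. *Suppose that $\Delta$ is the building of a semisimple group $G$ over a field $k$, and that $\Gamma\le G(k)$ has Zariski closure $H\le G(\bar k)$. If $H/H^\circ$ is solvable, in particular if $H$ is connected, then $\Gamma$ fixes a point of $C^u$.*

Here $C$ need not be closed or polyhedral, and $\Delta$ need not be thick.

Next let $k$ be any field, with separable closure $k_s$. Let a connected reductive $k$-group $G$ act on an affine $k$-scheme $X$ of finite type, and let $v\in X(k)$. For a cocharacter $\lambda$, write $v_\lambda=\lim_{t\to0}\lambda(t)v$ when the limit exists. Let $P_\lambda=U_\lambda\rtimes L_\lambda$ be the associated parabolic subgroup.

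The orbit $G(k)v$ is *cocharacter-closed* if it contains $v_\lambda$ for every $k$-cocharacter $\lambda$ for which $v_\lambda$ exists. These cocharacters span a closed convex cone in the vector building of $G$ over $k$. Its set of unit vectors is the *destabilising locus* $C_v(k)$.

**Theorem B.** *In this situation the following hold.*

1. *If $\lambda$ is a $k$-cocharacter and $v_\lambda\in G(k_s)v$, then $v_\lambda\in U_\lambda(k)v$.*
2. *If $G(k_s)v$ is not cocharacter-closed, there is a cocharacter $\lambda$ defined over $k$ such that:*
   * *$v_\lambda$ exists and lies outside $G(k_s)v$;*
   * *the stabiliser of $v$ in $G(k_s)$ lies in $P_\lambda(k_s)$;*
   * *$C_v(k_s)$ lies in the closed ball of radius $\pi/2$ about the direction of $\lambda$.*
3. *The following are equivalent: $G(k)v$ is cocharacter-closed; $G(k_s)v$ is cocharacter-closed; $C_v(k)$ is completely reducible. If they fail, some point of $C_v(k)$ is fixed by every isometry of $C_v(k)$.*

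Part 1 was known for perfect $k$ [BMRT, Theorems 3.1 and 3.3]. In part 3, descent from $k_s$ to $k$ was known. Ascent was known only under extra hypotheses, for example that the reduced stabiliser of $v$ is defined over $k$ [BHMR1], or that the destabilising locus is a subcomplex [BHMR2].

**Theorem C.** *Let $k\ne\mathbb F_2$ be a field. The building of $\mathrm{SL}_2(k)^4$ contains a compact three-dimensional convex set that has no pair of opposite points and has circumradius greater than $\pi/2$. The irreducible building of $\mathrm{SL}_8(k)$ contains a compact convex set that is not completely reducible and has circumradius greater than $\pi/2$. In both cases the bound holds even if centres are allowed anywhere in the building.*

Thus the Kleiner–Leeb question has a negative answer. Taking $k=\mathbb R$ gives examples in Tits boundaries of symmetric spaces. Optimising a Kempf-type function on $C$ forces radius at most $\pi/2$ [RC2, §2.3], so that method cannot prove Theorem A.

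We do not prove the strong conjecture in full. One case remains: by Remark 3.5, any counterexample yields one in which the group acts through a finite non-abelian simple group of order at most $N!$.

## 2. Unopposed points

We use standard facts from [AB] and [BH]. Buildings are simplicial, and their automorphisms act isometrically. The round sphere contributed by a central torus can be triangulated as a thin factor.

The Euclidean cone $\mathcal V$ over $\Delta$ is a CAT(0) space. Any two points $x,y\in\mathcal V$ lie in the cone over an apartment, which is a Euclidean vector space. The sum $x+y$ and the scalar product $\langle x,y\rangle$ do not depend on the apartment. Since $x+y$ is twice the midpoint of $[x,y]$, addition is continuous. It is not associative. A subset of $\Delta$ is convex if and only if its cone is closed under addition.

The next observation is known; compare [RC1, §4].

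**Lemma 2.1.** *Let $C$ be convex. If $x\neq 0$ lies in the cone over $C^u$ and $y$ lies in the cone over $C$, then $x+y$ is a nonzero point of the cone over $C^u$. In particular, $C^u$ is convex and has no pair of opposite points.*

*Proof.* We may assume that $y\ne0$ and that the directions $\hat x,\hat y$ differ. They are not opposite, so $x+y\neq0$, and its direction $z$ is interior to the arc $[\hat x,\hat y]$.

Suppose that $z'\in C$ is opposite to $z$. Choose a nontrivial initial segment $[z,w]$ of $[z,\hat y]$ lying in a closed simplex, and choose an apartment containing this simplex and $z'$. The half great circle from $z$ through $w$ to $z'$ lies in $C$, because $[z,w]$ and $[w,z']$ both have length less than $\pi$.

The arc $[\hat x,z]$ followed by this half circle is a local geodesic in $C$ of length greater than $\pi$. Its initial part of length $\pi$ is a geodesic [BH, II.1.4], and so ends at an opposite of $\hat x$. This is a contradiction. ∎

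## 3. Proof of Theorem A

Let $d=\dim\Delta$. A *cell* is an open simplex of $\Delta$, and $a$ denotes the number of cells in an apartment. Throughout this section, $Y\subset\Delta$ is a nonempty convex set with no pair of opposite points.

Let $\Sigma^m$ be the standard $m$-simplex. For $\mathbf x=(x_0,\dots,x_m)\in Y^{m+1}$, define $f_{\mathbf x}:\Sigma^m\to Y$ by sending $(t_0,\dots,t_m)$ to the direction of
$$(\cdots((t_0x_0+t_1x_1)+t_2x_2)+\cdots)+t_mx_m .$$
This vector is nonzero because $Y$ has no opposite pair. The map $f_{\mathbf x}$ is continuous, and the construction commutes with automorphisms. Its restriction to the facet $t_i=0$ is the map attached to the tuple with $x_i$ deleted.

Let $S(\mathbf x)$ be the set of cells met by the image of $f_{\mathbf x}$. Then $|S(\mathbf x)|\le a^m$. Indeed, for each cell of $S(x_0,\dots,x_{m-1})$ choose an apartment containing that cell and $x_m$. These apartments cover the image of $f_{\mathbf x}$, so the bound follows by induction.

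For a finite set $X\subset Y$, put $S(X)=\bigcup_{\mathbf x\in X^{d+1}}S(\mathbf x)$. Then
$$|S(X)|\le a^d|X|^{d+1}.\tag{3.1}$$

We need a classical lemma of Lebesgue type, familiar from topological Helly theorems.

**Lemma 3.1.** *If $f$ is a continuous map from $\Sigma^{d+1}$ to a finite complex $L$ of dimension at most $d$, then the images of the $d+2$ facets have a common point.*

*Proof.* Let $F_i$ be the facet $t_i=0$. If the claim fails, the open sets $L\setminus f(F_i)$ cover $L$. Since $\dim L\le d$, this cover has an open shrinking in which no point belongs to all $d+2$ sets.

A subordinate partition of unity defines a map $g:L\to\partial\Sigma^{d+1}$ with $gf(F_i)\subset F_i$ for every $i$. The straight-line homotopy shows that $gf|_{\partial\Sigma^{d+1}}$ is homotopic to the identity of $\partial\Sigma^{d+1}$. But this map extends over $\Sigma^{d+1}$, which is impossible. ∎

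**Lemma 3.2.** *There is $n=n(a,d)$ such that, for every sequence $x_1,\dots,x_n$ in $Y$, some $c$ with $1\le c<n$ satisfies*
$$S(\{x_1,\dots,x_c\})\cap S(\{x_{c+1},\dots,x_n\})\ne\emptyset .$$

*Proof.* For a set $J$ of indices, let $\mathbf x_J$ be the corresponding tuple, in increasing order of indices. For every $J$ of size $d+1$, number the cells of $S(\mathbf x_J)$ by distinct integers in $\{1,\dots,a^d\}$.

For each $I=\{i_0<\dots<i_{d+1}\}$, Lemma 3.1 provides a cell
$$\sigma(I)\in\bigcap_{s=0}^{d+1}S(\mathbf x_{I\setminus\{i_s\}}).$$
Colour $I$ by the list of the $d+2$ numbers that $\sigma(I)$ carries in these sets. There are at most $a^{d(d+2)}$ colours. By Ramsey's theorem, for $n$ large enough there is a set of $2d+4$ indices all of whose $(d+2)$-subsets have the same colour.

Suppose that two such subsets $I,I'$ differ only in their $s$-th entry. Then $\sigma(I)$ and $\sigma(I')$ carry the same number in the same set $S(\mathbf x_{I\setminus\{i_s\}})$, so they are equal.

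We can pass from the first $d+2$ of these indices to the last $d+2$ by changing one entry at a time, beginning with the largest. So these two subsets give the same cell. Take $c$ to be the largest index in the first subset. ∎

**Proposition 3.3.** *There is $N=N(a,d)$ such that every group $\Gamma\le\operatorname{Aut}\Delta$ stabilising $Y$ has an orbit of at most $N$ points in $Y$.*

*Proof.* Take $n$ from Lemma 3.2 and set
$$B=a^dn^{d+1},\qquad b=a^d(B+1)^{n(d+1)},\qquad N_0=Bb^2 .$$
It suffices to find a cell meeting $Y$ whose orbit has size at most $N_0$. The stabiliser of a cell acts on it by permuting its vertices, so we can then take $N=(d+1)!\,N_0$. Suppose there is no such cell.

We construct finite sets $X_1,\dots,X_n\subset Y$ with $|X_r|\le(B+1)^{r-1}$. Let $X_1$ be a single point. Given $X_r$, we claim that there are $\gamma_0,\dots,\gamma_B\in\Gamma$ such that the sets $\gamma_jS(X_r)$ are pairwise disjoint.

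Choose the $\gamma_j$ in turn. By (3.1) we have $|S(X_r)|\le b$. So at each step the forbidden elements form a union of at most $Bb^2=N_0$ cosets of stabilisers of cells meeting $Y$. By B. H. Neumann's lemma [N], if a group is covered by $m$ cosets, then one of the subgroups involved has index at most $m$. Hence the forbidden elements do not exhaust $\Gamma$, which proves the claim. Put
$$X_{r+1}=\gamma_0X_r\cup\dots\cup\gamma_BX_r .$$

Next we choose nested sets $Z_1\supset\dots\supset Z_n$, with $Z_c$ a translate of $X_{n-c+1}$, and points $x_c\in Z_c$. Start with $Z_1=X_n$ and any $x_1\in Z_1$.

For $c<n$, the set $Z_c$ is a union of $B+1$ translates of $X_{n-c}$ whose sets $S(\cdot)$ are pairwise disjoint. By (3.1), $|S(\{x_1,\dots,x_c\})|\le B$. So one of these translates, which we call $Z_{c+1}$, satisfies
$$S(Z_{c+1})\cap S(\{x_1,\dots,x_c\})=\emptyset .$$
Choose any $x_{c+1}\in Z_{c+1}$.

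For every $c<n$, all of $x_{c+1},\dots,x_n$ lie in $Z_{c+1}$. The resulting sequence contradicts Lemma 3.2. ∎

**Lemma 3.4.** *Let $g\in\operatorname{Aut}\Delta$ stabilise $Y$, and suppose that $g^p$ acts trivially on $Y$ for some prime $p$. Then $g$ fixes a point of $Y$.*

*Proof.* Let $E$ be the join of $d+2$ copies of $\mathbb Z/p$. It is a $d$-connected free $\mathbb Z/p$-complex. Fix $y\in Y$. The maps $f_{(g^{e_0}y,\dots,g^{e_{d+1}}y)}$, for $e_i\in\mathbb Z/p$, glue to an equivariant map $E\to Y$.

Let $L$ be the smallest subcomplex of the barycentric subdivision of $\Delta$ that contains the image. It is finite and $g$-stable. An automorphism that fixes an interior point of a simplex of the subdivision fixes that simplex pointwise. Hence $g^p$ acts trivially on $L$, and $L^g$ is a full subcomplex.

If $g$ has no fixed point in $Y$, the image of $E$ lies in $L\setminus L^g$. This space retracts equivariantly onto the subcomplex spanned by the non-fixed vertices, on which $\mathbb Z/p$ acts freely. But Dold's theorem [D] says that a $d$-connected free $\mathbb Z/p$-complex has no equivariant map to a free $\mathbb Z/p$-complex of dimension at most $d$. ∎

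*Proof of Theorem A.* By Lemma 2.1 we may take $Y=C^u$. Part 1 is then Proposition 3.3.

Suppose that $\Gamma_0\lhd\Gamma$ fixes a point of $Y$ and that $\Gamma/\Gamma_0$ is finite and solvable. Choose a chain $\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_r=\Gamma$ with quotients of prime order. Geodesics in $Y$ are unique, so each $Y^{\Gamma_i}$ is convex. It is also stable under $\Gamma_{i+1}$. Applying Lemma 3.4 repeatedly gives $Y^\Gamma\ne\emptyset$.

For part 2, take $\Gamma_0$ to be the kernel of the action on the orbit from part 1.

For part 3, let $y$ lie in that orbit, and let $P$ be the parabolic subgroup whose group of $k$-points is the stabiliser of $y$. Then $\Gamma\cap P$ has finite index in $\Gamma$, so $H^\circ\subset P$. Take $\Gamma_0=\Gamma\cap H^\circ$. ∎

**Remark 3.5.** In general, take $\Gamma_0$ as for part 2 and lift a composition series of $\Gamma/\Gamma_0$. If $Y^\Gamma=\emptyset$, then some $\Gamma_{i+1}$ acts without fixed points on the nonempty convex set $Y^{\Gamma_i}$. This action factors through a simple group of order at most $N!$, which is non-abelian by Lemma 3.4.

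## 4. Proof of Theorem B

Over an imperfect field, $v_\lambda$ can leave the rational orbit of $v$ while remaining in its geometric orbit. Polynomials over $\bar k$ do not detect this. We show that polynomials over a suitable *subfield* do, and then apply Kempf's optimisation argument [K] to them.

### 4.1. A lemma on Weil restriction

For a subfield $F\subset k_s$, put $R_F=k_s\otimes_F\bar k$. It is a $k_s$-algebra through the left factor and a $\bar k$-algebra through the right factor. It is well known that inseparable Weil restriction can make a non-smooth scheme empty. We need the following precise version.

**Lemma 4.1.** *Let $Z$ be an affine $k_s$-scheme of finite type with $Z(k_s)=\emptyset$. There is a subfield $F\subset k_s$, stable under $\operatorname{Gal}(k_s/k)$, such that $k_s/F$ is finite and purely inseparable and $Z(R_F)=\emptyset$.*

*Proof.* In characteristic zero take $F=k_s$. Assume that the characteristic is $p>0$, and write $Z=\operatorname{Spec}B$.

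Let $I\subsetneq B$ be an ideal. A nonempty geometrically reduced scheme of finite type over $k_s$ has a rational point. So $B/I$ is not geometrically reduced, and $(B/I)\otimes_{k_s}k_s^{1/p}$ has a nonzero element whose $p$-th power is zero. Expanding this element gives $x_i\in B$, not all in $I$, and $a_i\in k_s$, linearly independent over $k_s^p$, such that
$$\sum_i a_ix_i^p\in I.\tag{4.1}$$
Adjoin the $x_i$ to $I$ and repeat. Since $B$ is noetherian, we obtain a finite chain $0=I_0\subset\dots\subset I_n=B$ in which every step has this form.

Let $\mathcal B$ be a $p$-basis of $k$. It is also a $p$-basis of $k_s$. Choose $b_1,\dots,b_e\in\mathcal B$ so that all the $a_i$ from all the steps lie in $k_s^p(b_1,\dots,b_e)$. Put
$$F_m=k_s^{p^m}(\mathcal B\setminus\{b_1,\dots,b_e\}).$$
These fields are Galois-stable. The monomials in $b_1,\dots,b_e$ with exponents less than $p^m$ form a basis of $k_s$ over $F_m$. In particular, each family $(a_i)$ remains linearly independent over $F_1$. Also
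$$R_{F_m}\cong\bar k[z_1,\dots,z_e]/(z_1^{p^m},\dots,z_e^{p^m}),\qquad z_i=b_i\otimes1-1\otimes b_i .$$
So the kernel of $R_{F_{m+1}}\to R_{F_m}$ consists of the elements whose $p$-th power is zero.

Suppose that a $k_s$-homomorphism $\varphi:B\to R_{F_{m+1}}$ kills $I_j$. Then (4.1) gives $\sum a_i\varphi(x_i)^p=0$. The elements $\varphi(x_i)^p$ lie in the subring $F_1\otimes_{F_{m+1}}\bar k$, over which the $a_i$ are linearly independent. Hence every $\varphi(x_i)^p$ vanishes, and the composite $B\to R_{F_m}$ kills $I_{j+1}$.

A point of $Z(R_{F_n})$ would therefore give a homomorphism $B\to R_{F_0}=\bar k$ that kills $I_n=B$. This is impossible, so $F=F_n$ works. ∎

Embed $X$ equivariantly as a closed subscheme of a representation $V$ of $G$ over $k$.

For $F$ as in the lemma, $R=R_F$ is a finite local $\bar k$-algebra. By Weil restriction [CGP, A.5], $G(R)$ is a linear algebraic group over $\bar k$. It acts linearly on $V(R)=V(k_s)\otimes_F\bar k$. If $\lambda$ is a $k_s$-cocharacter and $v_\lambda$ exists, the weight decomposition of $v$ shows that the curve
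$$t\longmapsto\lambda(1\otimes t)v\qquad(t\in\bar k^\times)\tag{4.2}$$
extends to $t=0$ with value $v_\lambda$.

### 4.2. Proof of part 1

Let $Z=\{u\in U_\lambda:uv_\lambda=v\}$. Suppose that $Z(k_s)=\emptyset$, and choose $R$ with $Z(R)=\emptyset$. We apply the big cell argument of [BMRT, Theorem 3.3] to $G(R)$.

The set $P_\lambda(R)U_{-\lambda}(R)$ is open in $G(R)$, and orbit maps are open. So $P_\lambda(R)U_{-\lambda}(R)v_\lambda$ is a neighbourhood of $v_\lambda$ in $G(R)v_\lambda=G(R)v$. It therefore contains a point of the curve (4.2) with $t\ne0$. Thus $v=qu^-v_\lambda$ for some $q\in P_\lambda(R)$ and $u^-\in U_{-\lambda}(R)$.

The vector $q^{-1}v$ has only nonnegative $\lambda$-weights, whereas $u^-v_\lambda-v_\lambda$ has only negative ones. Hence $v=qv_\lambda$. Write $q=ul$ with $u\in U_\lambda(R)$ and $l\in L_\lambda(R)$. Comparing components of weight zero gives $lv_\lambda=v_\lambda$. So $u\in Z(R)$, a contradiction.

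We have shown that $v_\lambda\in U_\lambda(k_s)v$. When $v$ and $\lambda$ are defined over $k$, this implies $v_\lambda\in U_\lambda(k)v$ by [BMRT, Theorem 3.1]. ∎

### 4.3. Proof of part 2

Let $\mathcal V$ be the vector building of $G$ over $k_s$; see [R] or [BMR2]. Its apartments are the spaces $X_*(T)_{\mathbb R}$, for maximal tori $T$. A point $x$ has an associated parabolic subgroup $P_x$. Its stabiliser is $P_x(k_s)$, and it lies in the apartment of every maximal torus of $P_x$. It also defines a filtration
$$V_x^{\ge r}=\bigoplus_{\chi(x)\ge r}V_\chi$$
of $V(k_s)$, which does not depend on the apartment.

Fix a norm that is invariant under $G(k_s)$ and the Galois group, and is given on each apartment by a positive definite rational quadratic form. The sum of the squared weights of a faithful $k$-representation is such a form. The cone over $C_v(k_s)$ is
$$\Lambda=\{x\in\mathcal V:v\in V_x^{\ge0}\}.$$
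It meets each apartment in a rational polyhedral cone.

**Step 1: separating polynomials.** Choose a $k_s$-cocharacter $\mu$ such that $v_\mu$ exists and lies outside $G(k_s)v$. Apply Lemma 4.1 to the scheme $\{g:gv=v_\mu\}$. We obtain $F$ and $R$ with $v_\mu\notin G(R)v$.

By (4.2), $G(R)v_\mu$ lies in the boundary of the orbit $G(R)v$. This boundary is closed and does not contain $v$. So some polynomial on $V(R)$ vanishes on $G(k_s)v_\mu$ but not at $v$.

Regard $V(k_s)$ as a finite-dimensional vector space over the infinite field $F$. Let $\mathcal O$ be its algebra of $F$-valued polynomial functions. Expanding coefficients in an $F$-basis of $\bar k$, we find an element of $\mathcal O$ that vanishes on $G(k_s)v_\mu$ but not at $v$.

Both $G(k_s)$ and the Galois group act on $\mathcal O$ preserving degrees, the latter by $f\mapsto\sigma f\sigma^{-1}$. Let $S$ be the union of the $G(k_s)$-orbits of the finitely many Galois conjugates of $v_\mu$. A finite product of conjugates of our polynomial vanishes on $S$ but not at $v$. Let $m$ be its degree, and put
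$$M=\{f\in\mathcal O:\deg f\le m,\ f|_S=0\}.$$
This finite-dimensional space is stable under both groups, and it does not vanish at $v$.

**Step 2: a concave function.** For a maximal torus $T$, the weight decomposition of $V(k_s)$ induces a grading $\mathcal O=\bigoplus_\chi\mathcal O_\chi$, in which the $F$-linear forms on $V_\chi$ have weight $\chi$.

For $\tau\in\operatorname{Hom}(X^*(T),F^\times)\subset T(k_s)$ and $f\in\mathcal O_\chi$, we have $f(\tau w)=\chi(\tau)f(w)$. Since $F$ is infinite, it follows that $M$ is graded. For $x\in X_*(T)_{\mathbb R}$, define
$$h(x)=\min\{\chi(x): f(v)\ne0\text{ for some }f\in M_\chi\}.$$

This number does not depend on $T$. Indeed, the filtration $\mathcal O_{\le r}=\bigoplus_{\chi(x)\le r}\mathcal O_\chi$ is obtained from the filtration $V_x^{\ge\bullet}$ by taking the $F$-dual and then symmetric powers. Moreover, $h(x)$ is the least $r$ such that $M\cap\mathcal O_{\le r}$ does not vanish at $v$.

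By construction, $h$ is invariant under the Galois group and under the stabiliser of $v$ in $G(k_s)$. It is positively homogeneous and satisfies $h(x+y)\ge h(x)+h(y)$. It is nonnegative on $\Lambda$, because a monomial that is nonzero at $v$ involves only weights occurring in $v$.

Let $\lambda\in\Lambda$ be a cocharacter of $T$, and let $f\in M_\chi$. For $t\in F^\times$ we have $f(\lambda(t)v)=t^{\chi(\lambda)}f(v)$. Comparing constant terms, $f(v_\lambda)$ equals $f(v)$ if $\chi(\lambda)=0$, and equals $0$ otherwise. Therefore
$$h(\lambda)>0\iff M\text{ vanishes at }v_\lambda .\tag{4.3}$$
In particular, $h(\mu)>0$. Also, $M$ does not vanish at any point of $G(k_s)v$. So $h(\lambda)>0$ implies $v_\lambda\notin G(k_s)v$.

**Step 3: optimisation.** The set $D=\{x\in\Lambda:h(x)\ge1\}$ is nonempty and does not contain $0$. It meets each apartment in a rational polyhedron. Up to conjugacy only finitely many such polyhedra occur, because the weights of $V$ and of polynomials of degree at most $m$ form finite sets.

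Hence the norm attains its minimum on $D$ at a rational point $x_0$. This point is unique, since any two points lie in an apartment, where $D$ is convex. So $x_0$ is fixed by the Galois group and by the stabiliser of $v$.

For $y\in\Lambda$ and $t\ge0$ we have $x_0+ty\in D$. Thus $|x_0+ty|\ge|x_0|$, which gives $\langle x_0,y\rangle\ge0$.

Finally, $P_{x_0}$ is Galois-stable, so it is defined over $k$ and contains a maximal torus $T$ defined over $k$. The point $x_0$ is a Galois-fixed element of $X_*(T_{k_s})_{\mathbb Q}$. A positive integer multiple of it is a $k$-cocharacter with all the required properties. ∎

### 4.4. Proof of part 3

Suppose that $G(k_s)v$ is cocharacter-closed. Let $\lambda$ be a $k$-cocharacter for which $v_\lambda$ exists. By part 1, $v=uv_\lambda$ for some $u\in U_\lambda(k)$. So $G(k)v$ is cocharacter-closed. Moreover, $u\lambda u^{-1}$ fixes $v$. If $\lambda\neq0$, the inverse of this cocharacter gives a point of $C_v(k)$ opposite to $\lambda$.

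Now suppose that $x\in C_v(k)^u$. In an apartment containing $x$, the cone over $C_v(k)$ is rational polyhedral. Choose a cocharacter $\lambda$ in its relative interior. Then $\lambda=\varepsilon x+y$ for some $\varepsilon>0$ and some $y$ in the cone. By Lemma 2.1, $\lambda$ is nonzero and has no opposite, a contradiction. So $C_v(k)$ is completely reducible.

Suppose instead that $G(k_s)v$ is not cocharacter-closed. The cocharacter from part 2 shows that $G(k)v$ is not cocharacter-closed. It also shows that $C_v(k)$ lies within distance $\pi/2$ of one of its own points, so $C_v(k)$ is not completely reducible. By [BL, Proposition 1.4], a complete finite-dimensional CAT(1) space of radius at most $\pi/2$ has a point fixed by all its isometries. ∎

## 5. Proof of Theorem C

### 5.1. The construction

For $j\in\{1,2,3,4\}$, let $T_j$ be the tree formed by four rays, called *legs*, glued at their origins. Call one leg *negative*, and label the other three by the elements of $\{1,2,3,4\}\setminus\{j\}$. Since $|\mathbb P^1(k)|\ge4$, the product
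$$\mathcal T=T_1\times T_2\times T_3\times T_4$$
is a convex subcone of the cone over the building of $\mathrm{SL}_2(k)^4$. Its unit sphere is compact.

For $x\in\mathcal T$, put $t_j(x)=-|x_j|$ if $x_j$ lies on the negative leg, and $t_j(x)=|x_j|$ otherwise. Each $t_j$ is convex along geodesics. We call the $t_j$ the *coordinates*, and write $s=t_1+t_2+t_3+t_4$. A positive coordinate carries the label of its leg.

An *index* is a pair $\alpha=(i,J)$ with $i\in\{1,2,3,4\}$, $J\subset\{1,2,3,4\}\setminus\{i\}$ and $|J|\in\{1,2\}$. Put $w_J=1$ if $|J|=1$, and $w_J=3/5$ if $|J|=2$. Define
$$D_\alpha=\{x: x_j\text{ lies on the closed leg labelled }i\text{ for all }j\in J\}.$$
This set is closed and convex. Let $D_\alpha^\circ\subset D_\alpha$ be the subset on which $t_j>0$ for all $j\in J$. It is open in $\mathcal T$.

For small $\varepsilon>0$, set
$$\theta_\alpha=w_J\sum_{j\in J}(3t_j+t_i),\qquad f_\alpha=\theta_\alpha-\varepsilon w_J\sum_{j\in J}t_j+\frac s\varepsilon .$$
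Each $f_\alpha$ is a positive combination of the coordinates, so it is convex. Our example is the set $C$ of unit vectors in the closed cone
$$K=\{x\in\mathcal T: f_\alpha(x)\le0\text{ for every }\alpha\text{ with }x\in D_\alpha^\circ\}.$$
The cone $K$ contains the negative orthant, so $\dim C=3$.

### 5.2. Convexity

Each inequality is imposed only on part of the space. The next two lemmas show that at the edge of that part, a violation forces a larger violation of another inequality.

**Lemma 5.1.** *Let $0\ne x\in D_\alpha\setminus D_\alpha^\circ$ with $s(x)\ge0$. Then there is $\beta$ with $x\in D_\beta^\circ$ and $\theta_\beta(x)>\theta_\alpha(x)$.*

*Proof.* Write $\alpha=(i,J)$ and choose $j\in J$ with $t_j=0$. Let $M\ge m\ge r$ be the other three coordinates. Then $M>0$ and $r\ge-M-m$. Put
$$\Phi=\max\{\theta_\beta(x):x\in D_\beta^\circ\}.$$

We first show that $\Phi>M$.

* If $m<M$, the index given by the largest coordinate and its label yields $\Phi\ge2M-\max(m,0)>M$.
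* If $m=M$ and one of these two coordinates has a label $l$ with $t_l\ge0$, then $\Phi\ge3M$.
* Otherwise $m=M$, and both labels equal the position of the only negative coordinate $r$. Then $\Phi\ge\frac35(6M+2r)\ge\frac65M$.

If $J=\{j\}$, then $\theta_\alpha=t_i\le M<\Phi$, as required.

Now let $J=\{j,l\}$, so that $\theta_\alpha=\frac35(3t_l+2t_i)$. We have
$$3t_l+t_i\le\Phi .$$
This holds by the definition of $\Phi$ if $t_l>0$, and because $t_i\le M$ if $t_l=0$. So if $t_i\le0$, then $\theta_\alpha\le\frac35\Phi<\Phi$.

If $t_i>0$, then every coordinate is at least $-t_i-t_l$. The index given by coordinate $i$ and its label yields $\Phi\ge2t_i-t_l$. Hence
$$7(3t_l+2t_i)=8(3t_l+t_i)+3(2t_i-t_l)\le11\Phi ,$$
and $\theta_\alpha\le\frac{33}{35}\Phi<\Phi$. ∎

**Lemma 5.2.** *For all sufficiently small $\varepsilon$, the following holds. If $x\in D_\alpha\setminus D_\alpha^\circ$ and $f_\alpha(x)>0$, then there is $\beta$ with $x\in D_\beta^\circ$ and $f_\beta(x)>f_\alpha(x)$.*

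*Proof.* Otherwise there are unit vectors $x^{(n)}$ that are counterexamples for a sequence $\varepsilon_n\to0$. Passing to a subsequence, we may assume that $\alpha$ is fixed and that $x^{(n)}\to x\in D_\alpha\setminus D_\alpha^\circ$.

The inequality $f_\alpha(x^{(n)})>0$ gives $s(x^{(n)})\ge-O(\varepsilon_n)$, so $s(x)\ge0$. Take $\beta$ from Lemma 5.1. For large $n$ we have $x^{(n)}\in D_\beta^\circ$. The terms $s/\varepsilon_n$ cancel in the difference $f_\beta-f_\alpha$, so
$$f_\beta(x^{(n)})-f_\alpha(x^{(n)})\longrightarrow\theta_\beta(x)-\theta_\alpha(x)>0 .$$
This is a contradiction. ∎

Fix such an $\varepsilon$, with $\varepsilon\le1/10$.

**Proposition 5.3.** *$K$ is convex.*

*Proof.* Let $c:[0,1]\to\mathcal T$ be a geodesic with endpoints in $K$, and suppose that it leaves $K$. Consider the values $f_\alpha(c(u))$ over all pairs $(\alpha,u)$ with $c(u)\in D_\alpha$. Their maximum is attained and is positive. Fix an $\alpha$ that attains it.

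The set $c^{-1}(D_\alpha)$ is a compact interval, and $f_\alpha\circ c$ is convex. So the maximum is attained at an endpoint $u$ of this interval.

If $c(u)\in D_\alpha^\circ$, then $u\in\{0,1\}$ because $D_\alpha^\circ$ is open. This contradicts $c(0),c(1)\in K$. If $c(u)\notin D_\alpha^\circ$, then Lemma 5.2 gives a larger value, which is again a contradiction. ∎

### 5.3. There are no opposite points

For $x\in K$, let $M(x)=\max(0,t_1,\dots,t_4)$, and let $P(x)$ be the sum of the positive coordinates. Then
$$(1+\varepsilon^{-1})\,s\le P-(3-\varepsilon)M.\tag{5.1}$$
This is clear if $M=0$. Otherwise, apply the defining inequality for the largest coordinate and its label $i$, and use $t_i\ge s-P$.

Since $P\le4M$, (5.1) gives $s\le\varepsilon M$. So at most three coordinates are positive, and a second use of (5.1) gives
$$(1+\varepsilon^{-1})\,s\le\varepsilon M.\tag{5.2}$$

Suppose that $x,x'\in K$ are nonzero and $x+x'=0$. For each $j$, the points $x_j$ and $x'_j$ have the same length, and they lie on different legs unless both vanish. Scale so that $\max_j|x_j|=1$.

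Let $Q$ be the sum of $|x_j|$ over those $j$ for which $t_j(x)$ and $t_j(x')$ are both positive. Then
$$s(x)+s(x')=2Q\ge0 .$$
Since $s(x),s(x')\le\varepsilon$, we get $Q\le\varepsilon$ and $s(x),s(x')\ge-\varepsilon$.

One of the two points, say $x$, has at most two positive coordinates at which the other point is negative. Thus $P(x)\le2M(x)+\varepsilon$. Also $M(x)\ge(1-\varepsilon)/3$, because some coordinate of $x$ is $\pm1$ and $s(x)\ge-\varepsilon$. Applying (5.1) to $x$ and (5.2) to $x'$ gives
$$(1+\varepsilon^{-1})\bigl(s(x)+s(x')\bigr)\le2\varepsilon-\frac{(1-\varepsilon)^2}{3}<0 ,$$
a contradiction.

### 5.4. The radius

We exhibit a stable configuration in $K$, in the sense of [Mu] and [KLM]. Put $A=3-\varepsilon^2/2$. Let $y_i$ be the point with $t_i=-A$ whose other three coordinates equal $1$ and carry the label $i$.

If $y_i\in D_\alpha^\circ$, then $\alpha=(i,J)$ for some $J$. Since $w_J|J|\ge1$,
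$$f_\alpha(y_i)=w_J|J|\Bigl(\frac{\varepsilon^2}2-\varepsilon\Bigr)+\frac\varepsilon2<0 .$$
So $y_i\in K$.

Let $x$ be any point of the cone over the building of $\mathrm{SL}_2(k)^4$. We have $\langle x,y\rangle=\sum_j\pm|x_j||y_j|$, with a plus sign exactly when $x_j$ and $y_j$ lie on the same leg. The $j$-th factor contributes the following to $\sum_i\langle x,y_i\rangle$:

* $(A-3)|x_j|$, if $x_j$ lies on the negative leg;
* $-(A+1)|x_j|$, if it lies on a labelled leg;
* $-(A+3)|x_j|$, if it lies on any other leg.

Therefore
$$\sum_{i=1}^4\langle x,y_i\rangle\le-\frac{\varepsilon^2}2\,|x| .\tag{5.3}$$
So there is $\eta>0$ such that every point of the building lies at distance at least $\pi/2+\eta$ from the direction of some $y_i$. This proves the first assertion of Theorem C.

### 5.5. An irreducible example

Write $k^8=E_1\oplus\dots\oplus E_4$ with $\dim E_j=2$. The cone over the building of $\mathrm{SL}_8(k)$ consists of the real filtrations of $k^8$ of total weight zero. Those that are direct sums of filtrations of the $E_j$ form a closed convex subcone $\mathcal L$. It is the product of $\mathbb R^3$ with the cone for $\mathrm{SL}_2(k)^4$.

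Put $K'=\mathbb R^3\times K\subset\mathcal L$. This cone is convex and has a compact unit sphere. The point $y_1$ has no opposite in it.

Let $e_j\in\mathbb R^3$ have weight $3/4$ on $E_j$ and weight $-1/4$ on the other summands. For any filtration $x$ of total weight zero, $\langle x,e_j\rangle$ is the total weight of $x|_{E_j}$. Each step of $\bigoplus_jx|_{E_j}$ is contained in the corresponding step of $x$. Hence $\sum_j\langle x,e_j\rangle\le0$, with equality only if $x\in\mathcal L$.

Let $\bar x$ be the nearest point of $\mathcal L$ to $x$. For $y\in\mathcal L$ and $t>0$ we have $d(\bar x,ty)\le d(x,ty)$. Squaring and letting $t\to\infty$ gives $\langle x,y\rangle\le\langle\bar x,y\rangle$. By (5.3), it follows that $\sum_i\langle x,y_i\rangle\le0$.

Suppose that $x$ has nonnegative scalar product with all eight points $e_j,y_i$. Then all eight products vanish. So $x\in\mathcal L$, its $\mathbb R^3$-component is zero, and (5.3) gives $x=0$.

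Thus every unit vector has negative scalar product with one of these eight points of $K'$. On each chamber, identified with the model chamber, the eight products are linear forms drawn from a finite list. By compactness of the model chamber, their minimum is bounded above by a negative constant, uniformly over the building. So the circumradius exceeds $\pi/2$. ∎
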